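\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\dif{{\mathord{{\rm d}}}}
\def\e{\mathrm{e}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\<{\langle}
\def\>{\rangle}
\def\mR{{\mathbb R}}
\def\mC{{\mathbb C}}
\def\mZ{{\mathbb Z}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\bz{{\mathbf z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fm{{\mathfrak m}}
\def\la{\lessapprox}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
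\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Failure of propagation of chaos for the vortex model]
{Failure of propagation of chaos for the vortex model with stable noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ identical point vortices in the plane, perturbed by independent isotropic $\alpha$-stable processes and started from independent positions with a compactly supported density $\rho_0$. The formal limit is the fractional vorticity equation
$$
\p_t\rho=\Delta^{\alpha/2}\rho-{\rm div}(\rho\,K_2*\rho).
$$
For Brownian noise, finite entropy of $\rho_0$ is known to imply propagation of chaos. We prove that this is false for every $\alpha\in(0,2)$, and that the threshold is $L^{2/\alpha}$. Chaos propagates if $\rho_0\in L^p$ with $p>2/\alpha$. For every $p<2/\alpha$ there is $\rho_0\in L^p$ for which two given vortices remain correlated as $N\to\infty$, so that the empirical measure has no deterministic limit. Without noise, the same happens for every $p<\infty$. As an application, we show that uniqueness in law fails for the associated McKean--Vlasov SDE.

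\bigskip
\noindent\textbf{Keywords}: Propagation of chaos, Point vortices, Stable processes, Fractional Navier--Stokes equation, McKean--Vlasov SDEs, Spontaneous stochasticity

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} Primary: 60K35, 60H10; Secondary: 60G52, 76B47, 35A02
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A theorem of Fournier, Hauray and Mischler \cite{FHM}, which extends earlier work of Osada \cite{Os}, identifies the planar Navier--Stokes equation as the mean field limit of point vortices driven by independent Brownian motions. If the vortices start from independent positions whose law has finite entropy and a finite moment, they remain asymptotically independent, and their empirical measure converges to the vorticity of the fluid. For the limit equation, Gallagher and Gallay \cite{GG} proved uniqueness for every finite measure as initial vorticity.

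We ask what remains true for stable noise. Let $\alpha\in(0,2)$, and let $L,L^1,L^2,\dots$ be independent isotropic $\alpha$-stable processes in $\mR^2$ with generator $\Delta^{\alpha/2}:=-(-\Delta)^{\alpha/2}$. Consider
\begin{align}\label{PS}
\dif X^{N,i}_t=\frac1N\sum_{j\neq i}K_2(X^{N,i}_t-X^{N,j}_t)\dif t+\nu\,\dif L^i_t,\qquad K_2(x):=\frac{(-x_2,x_1)}{2\pi|x|^2},
\end{align}
where $1\leq i\leq N$ and $\nu\in\{0,1\}$. The initial positions are independent, have a common density $\rho_0$, and are independent of the noise. We write $\mu^N_t:=\frac1N\sum_i\delta_{X^{N,i}_t}$. As $N\to\infty$, each particle is expected to solve the McKean--Vlasov SDE
\begin{align}\label{MV}
\dif X_t=(K_2*\rho_t)(X_t)\dif t+\nu\,\dif L_t,\qquad \rho_t={\rm Law}(X_t),
\end{align}
whose marginals satisfy
\begin{align}\label{NS}
\p_t\rho=\nu\Delta^{\alpha/2}\rho-{\rm div}(\rho u),\qquad u=K_2*\rho.
\end{align}
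This is the fractional Navier--Stokes equation if $\nu=1$, and the Euler equation if $\nu=0$. One says that chaos propagates if $\mu^N_t$ converges in probability to a deterministic limit. This is equivalent to the convergence of the law of $(X^{N,1}_t,X^{N,2}_t)$ to a product measure \cite{Sz}.

Chen and Zhang \cite{CZ} constructed weak solutions of \eqref{MV} for $\nu=1$, $\alpha\in(1,2)$ and every initial law, using their estimates for nonlocal equations with supercritical drifts. Their result leaves open whether the solution is unique, and whether it describes the particles.

For $\nu=1$, equation \eqref{NS} is invariant under $\rho\mapsto r^\alpha\rho(r^\alpha t,rx)$, which multiplies $\|\rho_0\|_p$ by $r^{\alpha-2/p}$. Data in $L^p$ are therefore of three kinds:
\begin{enumerate}[\rm (i)]
\item (Subcritical case): $p>2/\alpha$.
\item (Critical case): $p=2/\alpha$.
\item (Supercritical case): $1\leq p<2/\alpha$.
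\end{enumerate}
The third case is absent for Brownian noise, and it is our main subject.

\subsection{Mean field limits of point vortices}

Without noise, Schochet \cite{Sc} showed that subsequences of the empirical measures converge to weak solutions in the sense of Delort \cite{De}. The whole sequence converges when the limit velocity is Lipschitz (Serfaty \cite{Se}) and when the vorticity is bounded (Rosenzweig \cite{Ro}). With Brownian noise, rates were obtained by Jabin and Wang \cite{JW}. In the negative direction, Han-Kwan and Nguyen \cite{HN} showed that instabilities can invalidate the Vlasov approximation at times of order $\log N$. To our knowledge, no example was known in which chaos fails for the vortex model at a fixed time from independent initial positions.

\subsection{Non-uniqueness for planar flows}

With an external force, non-uniqueness was proved by Vishik \cite{Vi} for the Euler equation and by Albritton and Colombo \cite{AC} for the fractional Navier--Stokes equation; see also \cite{MS}. Non-uniqueness for the unforced Euler equation with unbounded vorticity was obtained recently by Coiculescu \cite{Co}, by Hou, Qin, Song and Zhang \cite{HQSZ} and by Choi \cite{Ch}. In \cite{Co} the vorticity is nonnegative and lies in every $L^p$ with $p<\infty$.

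Non-uniqueness for \eqref{NS} does not by itself contradict propagation of chaos, since the particles might select one solution. The particle system has fluctuations of order one at the scales that contain few particles, so it cannot be expected to follow a solution that needs fine tuning at all scales. What is needed is two different evolutions that are both \emph{attracting} under the passage from small scales to large ones.

\subsection{Main results}

Our first main result is the following.

\begin{theorem}\label{T1}
Let $\alpha\in(0,2)$. Suppose that $\nu=1$ and $\beta\in(\alpha,2)$, or that $\nu=0$ and $\beta\in(0,2)$. There is a compactly supported probability density $\rho_0$, smooth away from the origin and with
$$
\rho_0(x)\leq C|x|^{-\beta},
$$
and there are $t_0,c_0>0$ and $\phi\in C^\infty_b(\mR^2)$, such that for all large $N$,
\begin{align}\label{main}
\bP\big(\<\mu^N_{t_0},\phi\>\leq0\big)\geq c_0,\qquad \bP\big(\<\mu^N_{t_0},\phi\>\geq1\big)\geq c_0.
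\end{align}
In particular, no subsequence of $\mu^N_{t_0}$ converges in probability to a deterministic measure, and
\begin{align}\label{cov}
\liminf_{N\to\infty}{\rm Cov}\big(\phi(X^{N,1}_{t_0}),\phi(X^{N,2}_{t_0})\big)>0.
\end{align}
\end{theorem}

The density belongs to $L^p$ for all $p<2/\beta$. Thus chaos fails in every supercritical $L^p$ when $\nu=1$. When $\nu=0$ it fails in every $L^p$ with $p<\infty$, so that boundedness cannot be weakened to $L^p$ in \cite{Ro}.

The same construction answers the uniqueness question for \eqref{MV}.

\begin{theorem}\label{T2}
Let $\nu=1$ and $0<\alpha<\beta<2$. The density in Theorem \ref{T1} can be chosen so that \eqref{MV} has two weak solutions with initial law $\rho_0$ and different laws at time $t_0$. Both have densities that are smooth for $t>0$ and bounded in $L^p$ for every $p<2/\beta$, and both satisfy $\int_0^1\|K_2*\rho_t\|_\infty\dif t<\infty$.
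\end{theorem}

The next result shows that the exponent $2/\alpha$ is sharp.

\begin{theorem}\label{T3}
Let $\nu=1$ and $p>2/\alpha$. For every compactly supported probability density $\rho_0\in L^p$ there is a solution $\rho$ of \eqref{NS} such that $\mu^N_t\to\rho_t$ weakly in probability for every $t>0$.
\end{theorem}

\begin{remark}\rm
We do not treat the critical case $p=2/\alpha$. The density in Theorem \ref{T1} is specially designed, and we make no claim about generic data. The constant $c_0$ is very small, but it does not depend on $N$.
\end{remark}

Here is the idea of the proof of Theorem \ref{T1}. The density $\rho_0$ is concentrated near an infinite sequence of collinear triples of equal vortices, called \emph{levels}, which shrink geometrically towards the origin. Level $k+1$ runs much faster than level $k$. Each triple starts near a hyperbolic relative equilibrium and eventually leaves it along a separatrix. This excursion gives a small kick to the next larger triple, with a sign that depends on the time of the excursion. The kick in turn sets the time at which the larger triple leaves. The normalized amplitudes $\fa_k$ of the unstable modes then satisfy
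\begin{align}\label{rec}
\fa_k=\fa_\circ+\cos\big(\lambda^{-1}\log(\fa_{k+1}/\fa_+)\big)+\text{small error},
\end{align}
where $\lambda=\sqrt3/2$. We choose the constants so that this map has two superattracting fixed points. The chain thus transmits one bit and corrects errors on the way. At a level that contains a bounded number of particles, the initial sampling sets the bit to either value with probability bounded below.

The picture of errors climbing through infinitely many scales in finite time is due to Lorenz \cite{Lo}, and its role for molecular noise is discussed in \cite{BMEG}. Cascades of shrinking unstable structures are used to prove non-uniqueness in, for example, \cite{HQSZ2}. Self-similar circuits appear for model equations in \cite{Ta,MR}. We also use the integrability of three vortices \cite{Ar}, the symmetrization of \cite{De,Sc}, and localization arguments in the spirit of Marchioro and Pulvirenti \cite{MP}. Theorem \ref{T3} is an application of Serfaty's modulated energy \cite{Se}.

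\subsection{Organization of the paper}

Section 2 collects basic facts about \eqref{PS} and \eqref{NS}. Section 3 studies one triple. In Section 4 we define $\rho_0$ and reduce the dynamics near each level to an ODE. In Section 5 we derive \eqref{rec} and prove Theorem \ref{T1}. Sections 6 and 7 contain the proofs of Theorems \ref{T2} and \ref{T3}.

The following notation is used throughout.
\begin{itemize}
\item We identify $\mR^2$ with $\mC$, and $x\cdot y$ is the real scalar product. $B_r(x)$ is a ball, and $B_r:=B_r(0)$.
\item $\chi$ is a smooth radial function with values in $[0,1]$, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$.
\item $K(x):=\ii/\bar x=2\pi K_2(x)$, $K(0):=0$, and $K_r(x):=(1-\chi(x/r))K(x)$ for the length scales $r$ introduced below.
\item $\<\mu,\phi\>:=\int\phi\,\dif\mu$.
\end{itemize}

\section{Preliminary}

\subsection{The particle system}

Let $g(x):=-\frac1{2\pi}\log|x|$. Then $h:=-\Delta^{\alpha/2}g$ is a positive multiple of $|x|^{-\alpha}$. Put $\cE(\mu):=\iint_{x\neq y}g(x-y)\mu(\dif x)\mu(\dif y)$. Up to the first collision, It\^o's formula and the oddness of $K_2$ give
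\begin{align}\label{Ito}
\begin{split}
\dif\<\mu^N_t,\phi\>&=\frac12\iint K_2(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,\mu^N_t(\dif x)\mu^N_t(\dif y)\dif t\\
&\quad+\nu\<\mu^N_t,\Delta^{\alpha/2}\phi\>\dif t+\dif M_t.
\end{split}
\end{align}
The double integral is at most $\|\nabla^2\phi\|_\infty$. The local martingale $M$ has predictable bracket $\frac\nu N\int\<\mu^N_t,\Gamma\phi\>\dif t$, where $\Gamma\phi(x):=c_\alpha\int|\phi(x+z)-\phi(x)|^2|z|^{-2-\alpha}\dif z$.

\begin{lemma}\label{L21}
Let $\rho_0\in L^p$, $p>1$, be a compactly supported probability density. Then \eqref{PS} has a unique global solution, and the particles never collide. Moreover, with $C$ independent of $N$ and $t$,
\begin{gather*}
\bE\,\cE(\mu^N_t)\leq\bE\,\cE(\mu^N_0),\qquad \bE\<\mu^N_t,|x|^{\alpha/2}\>\leq C(1+t),\\
|\bE\<\mu^N_t-\rho_0,\phi\>|\leq Ct\|\phi\|_{C^2_b}.
\end{gather*}
\end{lemma}

\begin{proof}
The drift is locally Lipschitz off the collision set. For $\psi(x)=\log(2+|x|^2)$, the functions $\nabla^2\psi$, $\Delta^{\alpha/2}\psi$ and $\Gamma\psi$ are bounded. By \eqref{Ito} and Doob's inequality, the supremum of $\<\mu^N_s,\psi\>$ over a bounded time interval, before any collision, is integrable. The drift conserves $\cE(\mu^N)$, and the noise contributes $-2\nu\iint_{x\ne y}h(x-y)\dif\mu^N\dif\mu^N\leq0$. Hence $\cE(\mu^N)$ is a local supermartingale. The quantity $\cE(\mu^N)+\<\mu^N,\psi\>$ is nonnegative and tends to infinity at a collision. This excludes collisions, and Fatou's lemma gives the first inequality. The other two follow from \eqref{Ito}, applied to $(1+|x|^2)^{\alpha/4}$ and to $\phi$.
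\end{proof}

\subsection{The limit equation}

For $\rho_0\in C^\infty_c$, equation \eqref{NS} has a global smooth solution (see \cite{Zh}), and it is the law of a solution of \eqref{MV}.

\begin{lemma}\label{L22}
Let $\nu=1$ and $1\vee\frac1\alpha<p<\infty$. Let $\rho^n_0\in C_c^\infty$ be probability densities that are supported in a fixed ball, are bounded in $L^p$ and converge weakly to $\rho_0$. Along a subsequence, the solutions $\rho^n_t$ of \eqref{NS} converge weakly, for every $t$, to the marginals $\rho_t$ of a weak solution of \eqref{MV}. The function $\rho$ is smooth for $t>0$ and bounded in $L^p$. On bounded time intervals, $\<\rho_t,|x|^{\alpha/2}\>$ is bounded, each norm $\|\rho_t\|_{H^k}$ is bounded by a power of $1/t$, and
\begin{align}\label{ub}
\|u_t\|_\infty\leq Ct^{-\frac1{\alpha p}},\qquad\|\nabla u_t\|_\infty\leq Ct^{-\frac2{\alpha p}}\log(\e+1/t).
\end{align}
\end{lemma}

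\begin{proof}
We first prove the bounds for $\rho^n$, and omit $n$. Since ${\rm div}\,u=0$, the $L^p$ norms do not increase, and Nash's inequality gives $\|\rho_t\|_\infty\leq Ct^{-a}$ with $a=\frac2{\alpha p}$ (see \cite{MM}). The bound on $u$ follows from $\|u\|_\infty\leq C\|\rho\|_\infty^{1/2}$, and the moment bound follows as in Lemma \ref{L21}. Let $k\geq2$ and $y=\|\nabla^k\rho\|_2^2$. The standard commutator and logarithmic inequalities \cite{MB} give
\begin{gather*}
\dot y+2\|\rho\|^2_{\dot H^{k+\alpha/2}}\leq C(\|\nabla u\|_\infty+\|\rho\|_\infty)y,\\
\|\nabla u\|_\infty\leq C(1+\|\rho\|_\infty)\log(\e+y).
\end{gather*}
By interpolation and $\|\rho\|_2^2\leq Ct^{-a}$,
$$
\dot y\leq Ct^{-a}y\log(\e+y)-c\,t^{\frac{a\alpha}{2k}}y^{1+\frac\alpha{2k}}.
$$
For large $A$ and $b$, the function $At^{-b}$ is a supersolution. Hence $y\leq At^{-b}$, which also gives the bound on $\nabla u$.

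The bound on $\|u^n_t\|_\infty$ is integrable in time. So the triples formed by $X^n_0$, $\int_0^\cdot u^n_s(X^n_s)\dif s$ and $L$ are tight. Along a subsequence they converge in law, and then $\rho^n_t\to\rho_t$ weakly for each $t$. For $t>0$, the $L^\infty$ bound implies that $u^n_t\to K_2*\rho_t$ locally uniformly. We can therefore pass to the limit in \eqref{MV} and in all the bounds.
\end{proof}

\section{Three vortices near a collinear equilibrium}

In Sections 3--6, $\beta\in(0,2)$ is fixed and $R$ is a large parameter. We set
\begin{align}\label{par}
\begin{gathered}
M:=\sqrt{\log\log R},\qquad\Lambda:=\frac{\log R}M,\qquad T:=(\log R)^2,\\
q:=\Lambda^{-1/\beta},\qquad\eps:=\Lambda q^2=q^{2-\beta},\qquad\lambda:=\tfrac{\sqrt3}2.
\end{gathered}
\end{align}
Constants $c$, $C$ and those in $O(\cdot)$ depend only on $\beta$. The symbol $o(1)$ refers to $R\to\infty$, uniformly in all other parameters. We write
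$$
A\la B\quad\text{if}\quad|A|\leq(\log R)^CB.
$$
Thus $\Lambda$, $q^{-1}$, $\eps^{-1}$, $T$ and $\e^{CM}$ are all $\la1$, while $(q+\eps)\e^{CM}=o(1)$.

\subsection{The separatrix}

Consider three vortices of unit mass with kernel $K$. Write their positions relative to their center as
\begin{align}\label{shape}
z_0=m,\qquad z_{1,2}=-\tfrac m2\pm\ii\sqrt3\,d,
\end{align}
and call $\bz=(d,m)\in\mC^2$ the \emph{shape}. The equations of motion are
\begin{align}\label{3v}
\dot d=\frac{\ii(\bar d^2+\frac14\bar m^2)}{2\bar d(\bar d^2+\frac34\bar m^2)},\qquad\dot m=\frac{\ii\bar m}{\bar d^2+\frac34\bar m^2},
\end{align}
which we abbreviate as $\dot\bz=\cV(\bz)$. The collinear relative equilibrium is $(\e^{\ii s/2},0)$. Its linearization in the variable $w=\e^{-\ii s/2}m$ is $\dot w={\sf L}w$, where
\begin{align}\label{lin}
{\sf L}w:=-\tfrac\ii2w+\ii\bar w,\qquad\pi_\pm w:=2\Re(\e^{\mp\ii\pi/3}w),\qquad\pi_\pm{\sf L}=\pm\lambda\pi_\pm.
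\end{align}
The unstable vector $e_+:=\frac12+\frac{\ii}{2\sqrt3}$ satisfies $\pi_+e_+=1$ and $\pi_-e_+=0$.

Put $a=d+\frac m2$, $b=-d+\frac m2$ and $D=a^3-b^3$. Then \eqref{3v} becomes
\begin{align}\label{ab}
\dot a=\ii\bar a^2/\bar D,\qquad\dot b=-\ii\bar b^2/\bar D.
\end{align}
The quantities $|a|^2+|b|^2=\frac13\sum|z_l|^2$ and $|D|=3^{-3/2}\prod_{l<l'}|z_l-z_{l'}|$ are conserved. Let
$$
\Sigma:=\{|a|^2+|b|^2=2,\ |D|=2\}.
$$
On $\Sigma$ we have $|z_l|\leq2$. The squares of the mutual distances add up to $18$, and the product of the distances is $6\sqrt3$, so each distance exceeds $1.1$. Fix a compact neighborhood $\cN$ of $\Sigma$ on which $|z_l|\leq3$ and the mutual distances exceed $1$. On $\cN$ define the smooth functions
$$
\sigma:=\Re(d\bar m),\qquad P:=-ab=-\tfrac16\sum z_l^2,\qquad G:=P+\ii\dot P,
$$
where $\dot P$ is the derivative of $P$ along $\cV$. Note that $G=0$ when $m=0$ and $|d|=1$. Finally, let
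\begin{gather*}
Y(s):=\frac1{1+\frac2{\sqrt3}\cosh(2\lambda s)},\qquad\Theta(s):=s-\int_{-\infty}^s\frac{Y(1+Y)}{2(1-Y)},\\
P_\circ:=\sqrt{1-Y}\,\e^{\ii\Theta},\qquad G_\circ:=P_\circ+\ii\dot P_\circ.
\end{gather*}

\begin{lemma}\label{L31}
Along a solution of \eqref{3v} in $\Sigma$, either $\sigma\equiv0$ and $G\equiv0$, or there are $s_c,\vartheta\in\mR$ with
$$
\sigma(s)^2=Y(s-s_c),\qquad P(s)=\e^{\ii\vartheta}P_\circ(s-s_c).
$$
Moreover, $|G_\circ(s)|\leq C\e^{-2\lambda|s|}$ and $\fm:=\int_\mR G_\circ\neq0$.
\end{lemma}

\begin{proof}
On $\Sigma$ we have $|a|^2=1+\sigma$ and $|b|^2=1-\sigma$. The identity $|D|^2=4$ and \eqref{ab} give
\begin{align}\label{sig}
\Re(\bar a^3b^3)=3\sigma^2-1,\qquad\dot\sigma=\tfrac12\Im(\bar a^3b^3).
\end{align}
Hence $4\dot\sigma^2=\sigma^2(3-6\sigma^2-\sigma^4)$. In particular $\sigma^2<\frac12$, and $\sigma$ vanishes either identically or nowhere. Also by \eqref{ab},
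$$
\frac{\dif}{\dif s}\arg a=\frac{2+3\sigma+\sigma^3}{4(1+\sigma)},\qquad\frac{\dif}{\dif s}\arg b=\frac{2-3\sigma-\sigma^3}{4(1-\sigma)}.
$$
These two rates differ when $\sigma\ne0$, so by \eqref{sig}, $\sigma$ is not a nonzero constant. Their sum is $1-\frac{\sigma^2(1+\sigma^2)}{2(1-\sigma^2)}$, and $|P|^2=1-\sigma^2$. If $\sigma\neq0$, the analytic function $v=\sigma^{-2}$ is not constant and solves $\dot v^2=3(v-1)^2-4$. Therefore $v=1/Y(\cdot-s_c)$. This proves the first assertion, and the bound on $G_\circ$ is immediate.

We have $G_\circ=H\e^{\ii\Theta}+\frac{\dif}{\dif s}\big[\ii(\sqrt{1-Y}-1)\e^{\ii\Theta}\big]$, where
$$
H:=\sqrt{1-Y}-\dot\Theta=Y^2\Big(\frac1{1-Y}-\frac1{2(1+\sqrt{1-Y})^2}\Big)\in\big[\tfrac12Y^2,2Y^2\big].
$$
Since $Y$ is even,
$$
\fm=2\e^{\ii\Theta(0)}\int_0^\infty H(s)\cos(\Theta(s)-\Theta(0))\dif s,
$$
and $0\leq\Theta(s)-\Theta(0)\leq s$. On $[0,\frac12]$ we have $Y>\frac13$, so this interval contributes at least $\frac1{36}\cos\frac12>0.02$ to the integral. On $[\frac12,\frac32]$ the integrand is nonnegative. As $Y(s)\leq\sqrt3\,\e^{-\sqrt3|s|}$, the rest is at most $\sqrt3\,\e^{-3\sqrt3}<0.01$ in absolute value.
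\end{proof}

\subsection{Perturbed trajectories}

A \emph{perturbed trajectory} is a Lipschitz path $\bz$ in $\cN$ such that
\begin{align}\label{pert}
|\bz(0)-(1,0)|\leq R^{-2},\qquad|\dot\bz-\cV(\bz)|\leq R^{-3/2}.
\end{align}
During a time $\la1$, the two conserved quantities stay within $R^{-1}$ of their values on $\Sigma$. By \L ojasiewicz's inequality \cite{BM}, the distance to the zero set of a polynomial is bounded, on a compact set, by a multiple of a positive power of that polynomial. Hence $\dist(\bz(s),\Sigma)\leq R^{-c}$. By Gronwall's inequality we can then fix an absolute constant $\delta\in(0,\frac14)$ with the following property, where $S:=\delta\lambda^{-1}\log R$.
\begin{enumerate}[{\bf (S)}]
\item On each subinterval of $[0,T]$ of length at most $2S$, a perturbed trajectory stays within $R^{-2\delta}$ of an exact solution in $\Sigma$.
\end{enumerate}
Define $\kappa$, $s_*$, $s_1$ and $\xi$ by
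\begin{align}\label{kap}
\kappa^{1-1/\Lambda}=144|\fm|q^4R^{-5},\qquad\e^{-\lambda s_*}=\kappa,\qquad s_1:=s_*-S,\qquad\xi:=\lambda-\tfrac32\ii.
\end{align}
Then $\kappa\leq R^{-5}\la\kappa$, $\kappa^{1/\Lambda}=\e^{-(5+o(1))M}$, $\kappa\e^{\lambda s_1}=R^{-\delta}$ and $\Lambda s_1\leq T$.

\begin{definition}\label{D32}
A perturbed trajectory has amplitude $\fa\in\mR$ if
$$
\sup_{s\leq s_1}|\bz(s)-(\e^{\ii s/2},0)|\leq R^{-\delta/2},\qquad|R^\delta\e^{-\ii s_1/2}m(s_1)-\fa e_+|\leq R^{-\delta/2}.
$$
\end{definition}

The next lemma computes the signal emitted by a triple. Let $s_\sharp:=\frac1{2\lambda}\log(4\sqrt3)$.

\begin{lemma}\label{L33}
Let a perturbed trajectory on $[0,T]$ have amplitude $\fa\in[\frac1{10},\Lambda^3]$, and put $s_c:=s_*+s_\sharp-\lambda^{-1}\log\fa$. Then
\begin{gather}
P(s)=\e^{\ii s_c}P_\circ(s-s_c)+o(1)\quad\text{for }|s-s_*|\leq S,\label{out1}\\
\int_0^{\Lambda s_1}\e^{-\xi s/\Lambda}\big(P(s)-\e^{\ii s}\big)\dif s=\e^{-\xi s_*/\Lambda}\big(\fm\,\e^{\ii s_c}+o(1)\big).\label{out2}
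\end{gather}
\end{lemma}

\begin{proof}
Consider the exact solution given by {\bf (S)} on $[s_1,s_*+S]$. At time $s_1$ it satisfies $d=\e^{\ii s_1/2}+o(1)$ and $m/d=\fa R^{-\delta}(e_++o(1))$. By \eqref{sig},
$$
\sigma(s_1)=(\tfrac12+o(1))\fa R^{-\delta},\qquad\dot\sigma(s_1)=(\tfrac\lambda2+o(1))\fa R^{-\delta}.
$$
So it is of the second kind in Lemma \ref{L31}, with parameters $s_c'>s_1$ and $\vartheta$. Since $Y(s)\sim\sqrt3\,\e^{2\lambda s}$ as $s\to-\infty$, we get $s_c'=s_c+o(1)$. Since $P(s_1)=\e^{\ii s_1}+o(1)$, we get $\e^{\ii\vartheta}=\e^{\ii s_c}+o(1)$. This proves \eqref{out1}.

The function $f=P-\e^{\ii s}$ is bounded and satisfies $f(0)=O(R^{-2})$ and $f+\ii\dot f=G+O(R^{-3/2})$. Integration by parts gives
$$
\Big(1+\frac{\ii\xi}\Lambda\Big)\int_0^{\Lambda s_1}\e^{-\xi s/\Lambda}f\,\dif s=\int_0^{\Lambda s_1}\e^{-\xi s/\Lambda}G\,\dif s+O(R^{-1}).
$$
Every negative power of $R$ is $o(\e^{-\lambda s_*/\Lambda})$. We split the last integral into three parts. The part over $[0,s_1]$ is $\la R^{-\delta/2}$, by Definition \ref{D32}. On $[s_1,s_*+S]$ we have $G=\e^{\ii\vartheta}G_\circ(\cdot-s_c')+O(R^{-2\delta})$, with $|s_c'-s_*|=O(\log\Lambda)$. By dominated convergence, this part equals the right side of \eqref{out2}.

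After that, the triple may make further excursions at times that we do not control. However, by {\bf (S)} and Lemma \ref{L31}, the integral of $|G|$ over any interval of length $S$ is at most $C$. So the third part is at most
$$
C\sum_{n\geq1}\e^{-\lambda(s_*+nS)/\Lambda}=C\e^{-\lambda s_*/\Lambda}\sum_{n\geq1}\e^{-n\delta M}=o(\e^{-\lambda s_*/\Lambda}).\qedhere
$$
\end{proof}

\section{The initial law and localization estimates}

We assume from now on that $\alpha<\beta$. When $\nu=0$ this is no restriction, since $\alpha$ plays no role. Let $\eta:=\e^{-R}$, and fix an integer $J\geq3$ with $\beta J\geq5$ and $(2-\beta)J\geq5$. Then
\begin{align}\label{J}
\eps^J\leq q^5,\qquad\Lambda^{-J}\leq q^5.
\end{align}
Constants $C_R$ may depend on $R$, $\alpha$ and $\beta$, but on no other parameter.

\subsection{The initial law}

Let $\ell>0$ and $\varphi\in\mR$. For $k\geq0$, the size, the mass per vortex and the time unit of level $k$ are
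$$
\ell_k:=\ell q^k,\qquad\gamma_k:=\tfrac{1-\eps}3\eps^k,\qquad\tau_k:=2\pi\ell_k^2/\gamma_k=\tau_0\Lambda^{-k}.
$$
Fix a smooth probability density $\varrho$ supported in $B_\eta$. With $z_l(d,m)$ as in \eqref{shape}, put
$$
\varrho[m]:=\sum_{l=0}^2\varrho(\cdot-z_l(1,m)),\qquad\cT_kf(x):=\gamma_k\ell_k^{-2}f(x/\ell_k-R\e^{\ii\varphi}).
$$
Given numbers $m^0_k,m_k^+,m_k^-$ of modulus at most $R^{-5/2}$, define
\begin{align}\label{rho0}
\rho_0:=\sum_{k\geq0}\cT_k\big((1-2\eta)\varrho[m_k^0]+\eta\varrho[m_k^+]+\eta\varrho[m_k^-]\big).
\end{align}
These numbers, $\varphi$ and $\ell$ are chosen in Section 5. The function $\rho_0$ is a compactly supported probability density, smooth away from $0$. Since $\gamma_k\ell_k^{-2}$ is proportional to $\ell_k^{-\beta}$, it is bounded by a multiple of $|x|^{-\beta}$.

For $k_*\geq1$, let $\rho_0^{k_*,\pm}$ be obtained from \eqref{rho0} by replacing the term $k=k_*$ with $\cT_{k_*}\varrho[m^\pm_{k_*}]$. Fix $k_*$ and a sign. In this section and the next, $\mu_t$ is one of the following.
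\begin{enumerate}
\item[{\bf (P)}] The empirical measure of \eqref{PS} with initial density $\rho_0^{k_*,\pm}$, where $N\gamma_{k_*}\geq1$.
\item[{\bf (D)}] The smooth solution of \eqref{NS} whose datum is $\rho_0^{k_*,\pm}$ with the levels $k\geq k'$ replaced by one nonnegative smooth bump of the same mass. Here $k'\geq k_*+J$, and the bump is a dilation of a fixed profile to the ball of radius $R\ell_{k'}$ centered at $0$.
\end{enumerate}
To level $k$ we attach three \emph{markers}, which solve
$$
\dot y_{k,l}=\frac1{2\pi}\int K_{\ell_k}(y_{k,l}-y)\mu_t(\dif y),\qquad l=0,1,2.
$$
They start from $\ell_k(R\e^{\ii\varphi}+z_l(1,m))$, where $m=m^0_k$ if $k\neq k_*$ and $m=m^\pm_{k_*}$ if $k=k_*$. The kernel is bounded and Lipschitz, so the markers are well defined and adapted. Let $\bz_k(s)$ be the shape of $(y_{k,l}(\tau_ks)/\ell_k)_l$.

\subsection{The units of level $k$}

Fix $0\leq k\leq k_*$, and measure length, mass and time in the units $\ell_k$, $\gamma_k$ and $\tau_k$. The Biot--Savart kernel becomes $K$, each particle has mass $1/(N\gamma_k)$, and the coefficient of $\Delta^{\alpha/2}$ becomes
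\begin{align}\label{nuk}
\nu_k:=\nu\tau_k\ell_k^{-\alpha}=\frac{6\pi\nu}{1-\eps}\,\ell^{2-\alpha}q^{(\beta-\alpha)k}.
\end{align}
We take $\ell$ so small that $\nu_0\leq1$. To remove the sweeping by the larger levels, we place the origin at the point $Z(t)$ given by
$$
\dot Z=\int K_R(Z-y)\mu_t(\dif y),\qquad Z(0)=R\e^{\ii\varphi}.
$$
From now on $\mu_t$ denotes the measure in these units and this frame. Level $k+j$ has vortices of mass $\eps^j$ and size $q^j$, and it is initially centered at
$$
\zeta_j:=R(q^j-1)\e^{\ii\varphi},\qquad\zeta_\infty:=-R\e^{\ii\varphi}.
$$
We denote its markers by $z_{j,l}(t)$, and put $P_j(s):=P(\bz_{k+j}(s))$. Indices $j<-k$ are always omitted.

For an adapted test function $\phi(t,x)$ that is Lipschitz in $t$ and smooth in $x$, It\^o's formula gives
\begin{align}\label{weak}
\<\mu_t,\phi_t\>=\<\mu_0,\phi_0\>+\int_0^t\big(\<\mu_s,\p_s\phi\>+\cB(\mu_s,\phi_s)\big)\dif s+e_\phi(t).
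\end{align}
Here $\cB(\mu,\phi):=\frac12\iint\cH_\phi\,\dif\mu\,\dif\mu$, with
$$
\cH_\phi(x,y):=\nabla\phi(x)\cdot[K(x-y)-K_R(-y)]+\nabla\phi(y)\cdot[K(y-x)-K_R(-x)].
$$
The error $e_\phi(t)$ is $\nu_k\int_0^t\<\mu_s,\Delta^{\alpha/2}\phi_s\>\dif s$, plus a martingale in case {\bf (P)}. Complex test functions are treated by linearity.

Put $R_*:=Rq^{-J}$. The measure $\mu_0$ is supported in the union $\cS$ of the sets
$$
B_{R^{1/2}}(\zeta_j)\ \ (|j|<J),\qquad B_{2Rq^J}(\zeta_\infty),\qquad\{|x|\geq R_*/2\}.
$$
We denote their $R^{1/2}$-neighborhoods by $\cC_j$, $\cC_J$ and $\cC_{-J}$, respectively, and call them \emph{zones}. The distance between two zones is at least $cRq^{J-1}$. Nothing will be known about the motion inside $\cC_{\pm J}$.

Let $\theta$ be a smooth function with values in $[0,1]$, supported in $B_{1/16}$, equal to $1-|x|^2$ on $B_{1/32}$, and with $1-\theta\geq c(|x|^2\wedge1)$. We shall apply \eqref{weak} only to the following functions:
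\begin{enumerate}[\rm (a)]
\item $\varpi(x):=(R^2+|x|^2)^{-1}$ and $(1-\chi(x/R_*))\varpi(x)$;
\item $\chi_j(x):=\chi((x-\zeta_j)/R^{3/4})$ and $(x-\zeta_j)^2\chi_j(x)$ for $|j|<J$, together with $\chi_J(x):=\chi((x-\zeta_\infty)/(32Rq^J))$;
\item $\psi_n$ for $0\leq n\leq R^{1/4}-1$, where $0\leq\psi_n\leq1$, $\psi_n=0$ if $\dist(\cdot,\cS)\leq nR^{1/4}$, $\psi_n=1$ if $\dist(\cdot,\cS)\geq(n+1)R^{1/4}$, and $|\nabla^i\psi_n|\leq CR^{-i/4}$ for $i=1,2$;
\item $\theta_{j,l}(t,x):=\theta((x-z_{j,l}(t))/q^j)\chi_j(x)$ for $|j|<J$;
\item $\phi_n(x):=x^{-n}(1-\chi(x/R))$ for $2\leq n\leq5$.
\end{enumerate}
Let $W(t):=\<\mu_t,\varpi\>$ and $t_*:=T\wedge\inf\{t:W(t)>R^{-3/2}\}$. Let $\bar\mu_0$ be $\rho_0^{k_*,\pm}$ in the present coordinates. We denote by $\Omega_k$ the event that every $\phi$ in the list satisfies
$$
|\<\mu_0-\bar\mu_0,\phi_0\>|\leq\eta\quad\text{and}\quad\sup_{t\leq t_*}|e_\phi(t)|\leq\eta.
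$$

\begin{lemma}\label{L41}
In case {\bf (P)}, $\bP(\Omega_k^c)\leq C_R(\nu_k+1/(N\gamma_k))$. In case {\bf (D)}, $\Omega_k$ holds if $C_R(\nu_k+\eps^{k'-k})\leq1$.
\end{lemma}

\begin{proof}
The list has at most $C_R$ members, and each satisfies $|\phi|+|\nabla\phi|+|\nabla^2\phi|\leq C_R\varpi$. Splitting the jump integrals at $|z|=1$ and $|z|=1+|x|/2$ shows that $|\Delta^{\alpha/2}\phi|+\Gamma\phi\leq C_R\varpi$. Hence, up to time $t_*$, the first part of $e_\phi$ is at most $C_R\nu_k$, and the bracket of the martingale is at most $C_R\nu_k/(N\gamma_k)$. Next, since $\eps^jq^{-2j}=\Lambda^j$,
\begin{align}\label{W0}
\<\bar\mu_0,\varpi\>\leq CR^{-2},\qquad\<\bar\mu_0,(1-\chi(\cdot/R_*))\varpi\>\leq CR^{-2}\Lambda^{-J}.
\end{align}
In case {\bf (P)}, $\<\mu_0-\bar\mu_0,\phi_0\>$ is therefore centered with variance at most $C_R/(N\gamma_k)$. In case {\bf (D)} it is at most $C_R\eps^{k'-k}$. The inequalities of Doob and Chebyshev complete the proof.
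\end{proof}

\subsection{Localization}

In the rest of this section we argue pathwise on $\Omega_k$. A quantity is \emph{negligible} if it is $O(\exp(-cR^{1/4}))$. This property survives square roots and multiplication by $\exp((\log R)^C)$.

Put $r_x:=R+|x|$. We claim that
\begin{align}\label{H1}
|\nabla\phi|\leq r_x^{-3},\ |\nabla^2\phi|\leq r_x^{-4}\quad\Longrightarrow\quad|\cH_\phi(x,y)|\leq C\varpi(x)\varpi(y).
\end{align}
Indeed, let $|x|\leq|y|$. If $r_y\leq4r_x$, then $|K(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))|\leq Cr_x^{-4}$, and the terms with $K_R$ obey the same bound. If $r_y>4r_x$, the first bracket in $\cH_\phi$ is at most $C|x|r_y^{-2}$ and the second is at most $Cr_x^{-1}$. This proves \eqref{H1}.

\begin{lemma}\label{L42}
For $t\leq T$, we have $W(t)\leq CR^{-2}$, and the mass outside the zones is negligible. Moreover, $\mu_t(\cC_j)-3\eps^j$ is negligible for $|j|<J$, and
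\begin{align}\label{tails}
\int_{\cC_J\cup\cC_{-J}}\varpi\,\dif\mu_t\leq CR^{-2}q^5.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{weak}, \eqref{W0} and \eqref{H1}, $W(t)\leq CR^{-2}+CTR^{-3}+2\eta$ for $t\leq t_*$. Hence $t_*=T$ and $W\leq CR^{-2}$. The same argument for the second function in (a), together with \eqref{J}, gives \eqref{tails} for $\cC_{-J}$. It also follows that $\mu_t(B_{2R_*})\la1$.

Suppose that $\nabla\phi$ is supported in a set $E\subset B_{R_*}$. If $x,y\in B_{2R_*}$, then $\cH_\phi(x,y)$ is at most $C(\|\nabla^2\phi\|_\infty+R^{-1}\|\nabla\phi\|_\infty)$, and it vanishes unless $x$ or $y$ lies in $E$. If $x\in E$ and $y\notin B_{2R_*}$, it is at most $C\|\nabla\phi\|_\infty R_*\varpi(y)$. Therefore
\begin{align}\label{H2}
|\cB(\mu_t,\phi)|\la\big(\|\nabla^2\phi\|_\infty+R^{-1}\|\nabla\phi\|_\infty\big)\mu_t(E).
\end{align}
Let $v_n:=\sup_{t\leq T}\<\mu_t,\psi_n\>$. We have $v_0\la1$, $\<\mu_0,\psi_n\>=0$, and $\psi_{n-1}=1$ on the support of $\nabla\psi_n$. So \eqref{H2} gives $v_n\leq R^{-1/3}v_{n-1}+\eta$. The last $v_n$ is thus negligible, and it bounds the mass outside the zones.

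For $-J<j\leq J$, the function $\chi_j$ equals $1$ on $\cC_j$ and vanishes on the other zones. By \eqref{H2}, $\<\mu_t,\chi_j\>$ changes by a negligible amount. This gives the masses of the zones, and \eqref{tails} for $\cC_J$ follows from \eqref{J}.
\end{proof}

For $|j|<J$ and $z\in\cC_j$, the velocity induced by the other zones in the moving frame is
$$
U_j(t,z):=\sum_{j'\neq j}\int_{\cC_{j'}}K(z-y)\mu_t(\dif y)-\int K_R(-y)\mu_t(\dif y).
$$
Combining the two kernels for $y\in\cC_{-J}$ and using Lemma \ref{L42}, we get
\begin{align}\label{U}
|U_j|\la R^{-1},\qquad|\nabla U_j|\la R^{-2}.
\end{align}

\begin{lemma}\label{L43}
Let $|j|<J$ and $t\leq T$. Up to negligible errors,
\begin{gather}
\<\mu_t,f\chi_j\>=\eps^j\sum_lf(z_{j,l})\quad\text{if }\|f\|_{W^{1,\infty}({\rm supp}\chi_j)}\leq R^C,\label{point}\\
\dot z_{j,l}=\eps^j\sum_{l'\neq l}K(z_{j,l}-z_{j,l'})+U_j(t,z_{j,l}).\label{mark}
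\end{gather}
The center of the markers is at a distance $\la R^{-1}$ from $\zeta_j$, and $\bz_{k+j}$ is a perturbed trajectory on $[0,\Lambda^jT]$.
\end{lemma}

\begin{proof}
We first work up to the time when the shape leaves $\cN$ or the center leaves $B_1(\zeta_j)$. Until then the factor $\chi_j$ in $\theta_{j,l}$ can be ignored, and the three functions $\theta_{j,l}$ have disjoint supports. Put
$$
E(t):=\Big\<\mu_t,\chi_j-\sum_l\theta_{j,l}\Big\>\geq c\int\chi_j(x)\Big(1\wedge\min_l\frac{|x-z_{j,l}|^2}{q^{2j}}\Big)\mu_t(\dif x).
$$
Fix $l$, and write $z=z_{j,l}$ and $\tilde\chi=\chi((\cdot-z)/q^j)$. The velocity of the frame cancels in \eqref{weak}, and $\tilde\chi=1$ on the support of $\theta_{j,l}$. Hence
\begin{align*}
&\<\mu,\p_t\theta_{j,l}\>+\cB(\mu,\theta_{j,l})\\
&\quad=\frac12\iint\tilde\chi(x)\tilde\chi(y)K(x-y)\cdot(\nabla\theta_{j,l}(x)-\nabla\theta_{j,l}(y))\,\dif\mu\,\dif\mu\\
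&\qquad+\iint(1-\tilde\chi(y))\nabla\theta_{j,l}(x)\cdot[K(x-y)-K(z-y)]\,\dif\mu\,\dif\mu.
\end{align*}
The first integrand is at most $Cq^{-2j}$. It vanishes if $x,y\in B_{q^j/32}(z)$, because $K(x-y)\cdot(x-y)=0$. So the first term is $\la E$. The second integrand is at most $Cq^{-2j}|x-z|^2|y-z|^{-2}$, and it vanishes unless $|x-z|\leq q^j/16$ and $|y-z|\geq q^j/8$. By Lemma \ref{L42}, the second term is also $\la E$.

Now $E(0)$ and the variation of $\<\mu_t,\chi_j\>$ are negligible. By \eqref{weak} and Gronwall's inequality, $E(t)$ is negligible. Using \eqref{weak} once more, $\<\mu_t,\theta_{j,l}\>-\eps^j$ is negligible. The Cauchy--Schwarz inequality then gives \eqref{point}. Inserting \eqref{point} into the equation of the markers gives \eqref{mark}.

By \eqref{U} and \eqref{mark}, the center moves by $\la R^{-1}$, and $|\dot\bz_{k+j}-\cV(\bz_{k+j})|\la R^{-2}$. As noted after \eqref{pert}, the shape then stays within $R^{-c}$ of $\Sigma$. So neither exit occurs before time $T$.
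\end{proof}

The field acting on level $k$ is described by the moments $A_n(t):=\<\mu_t,\phi_n\>$. We compare them with the deterministic quantities
\begin{gather*}
A_n^\circ:=\sum_{j\geq-k,\,j\neq0}\eps^j\sum_l\big(\zeta_j+q^jz_l(1,0)\big)^{-n},\qquad B^\circ:=\cB\Big(\sum_{|j|<J}3\eps^j\delta_{\zeta_j},\phi_3\Big),\\
\hat A_3(t):=A_3^\circ+B^\circ t-36\sum_{0<|j|<J}\zeta_j^{-5}\eps^jq^{2j}\big(\e^{\ii\Lambda^jt}-1\big).
\end{gather*}
These depend only on $k$, $R$, $\beta$ and $\varphi$.

\begin{lemma}\label{L44}
For $t\leq T$ and $2\leq n\leq5$, we have $|A_n|\leq CR^{-n}$, $|A_n-A_n^\circ|\la R^{-n-2}$ and $|A_3-\hat A_3|\la R^{-5}$. For $t\leq s_1$,
\begin{align}\label{A3}
\begin{split}
A_3(t)-\hat A_3(t)&=-36\,\zeta_1^{-5}\Lambda q^4\big(P_1(\Lambda t)-\e^{\ii\Lambda t}\big)\\
&\quad+O\big(R^{-5}q^4(q+\eps^2)(1+t)\big).
\end{split}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from $W\leq CR^{-2}$. The bumps of level $k+j$ lie within $CR^{-5/2}q^j$ of the points that define $A_n^\circ$, so $|A_n(0)-A_n^\circ|\leq CR^{-n-7/2}$. By \eqref{H1},
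$$
|\cH_{\phi_n}(x,y)|\leq CR^{2-n}\varpi(x)\varpi(y).
$$
With \eqref{weak}, this gives the second bound. The third follows, since $|\hat A_3-A^\circ_3|\la R^{-5}$.

We now compute $\cB(\mu_t,\phi_3)$ more precisely. Pairs $(x,y)$ with a point outside the zones contribute a negligible amount. By \eqref{tails}, pairs with a point in $\cC_{\pm J}$ contribute $O(R^{-5}q^5)$. Let $|j|,|j'|<J$. If $j\ne j'$, then on $\cC_j\times\cC_{j'}$ the function $\cH_{\phi_3}$ differs from $\cH_{\phi_3}(\zeta_j,\zeta_{j'})$ by $\la R^{-11/2}$. It vanishes on $\cC_0\times\cC_0$. For $j\neq0$, $\phi_3$ is holomorphic on $\cC_j$, so on $\cC_j\times\cC_j$,
$$
\big|\cH_{\phi_3}(x,y)-\cH_{\phi_3}(\zeta_j,\zeta_j)-12\zeta_j^{-5}(x-y)K(x-y)\big|\la R^{-11/2},
$$
where $(x-y)K(x-y)$ is a product of complex numbers. Let $F_j$ be the integral of this product over $\cC_j\times\cC_j$. We have shown that
$$
\cB(\mu_t,\phi_3)=B^\circ+6\sum_{0<|j|<J}\zeta_j^{-5}F_j+O(R^{-5}q^5).
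$$
On the other hand, \eqref{U} gives $|\cB(\mu_t,(x-\zeta_j)^2\chi_j)-F_j|\la R^{-1/2}$. By Lemma \ref{L43},
$$
\<\mu_t,(x-\zeta_j)^2\chi_j\>=-6\eps^jq^{2j}P_j(\Lambda^jt)+O(R^{-1}).
$$
We use \eqref{weak} to express $\int_0^tF_j$ through this quantity. Since $P_j(0)=1+O(R^{-5})$, we obtain
$$
A_3-\hat A_3=-36\sum_{0<|j|<J}\zeta_j^{-5}\eps^jq^{2j}\big(P_j(\Lambda^jt)-\e^{\ii\Lambda^jt}\big)+O(R^{-5}q^5(1+t)).
$$
The terms with $j\geq2$ add up to $O(R^{-5}\eps^2q^4)$. If $j\leq-1$ and $t\leq s_1$, then $\Lambda^jt\leq CM$. By \eqref{pert} and Gronwall's inequality, $|P_j(\Lambda^jt)-\e^{\ii\Lambda^jt}|\leq R^{-1}$ in that case. Finally, $\eps q^2=\Lambda q^4$.
\end{proof}

\section{Transmission of a bit: Proof of Theorem \ref{T1}}

We keep the notation of Section 4. The first step is to cancel the deterministic forcing of level $k$ by a small initial displacement.

Let $d^\circ$ solve
$$
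\dot d^\circ=\frac{\ii}{2\bar d^\circ}+\ii\bar A_2^\circ\bar d^\circ,\qquad d^\circ(0)=1.
$$
If $\dot d=\frac\ii{2\bar d}+f$, then
\begin{align}\label{polar}
\frac{\dif}{\dif t}|d|^2=2\Re(\bar df),\qquad\frac{\dif}{\dif t}\arg d=\frac1{2|d|^2}+\Im\frac fd.
\end{align}
Integrating these identities in turn shows that the effect of $f$ grows at most quadratically in time. In particular $|d^\circ-\e^{\ii t/2}|\la R^{-2}$ on $[0,T]$. Define
\begin{align*}
{\sf B}(t)w&:=\ii\big(\e^{-\ii t}(\bar d^\circ)^{-2}-1-\e^{-\ii t}\bar A_2^\circ\big)\bar w,\\
f_0(t)&:=\e^{-\ii t/2}\big(-2\ii\,\overline{\hat A_3}\,(\bar d^\circ)^2+6\ii\bar A_5^\circ(\bar d^\circ)^4\big).
\end{align*}
Then $\|{\sf B}\|\la R^{-2}$ and $|f_0|\leq CR^{-3}$. By \eqref{lin} and the contraction principle, the problem
$$
\dot w=({\sf L}+{\sf B})w+f_0\ \text{ on }[0,T],\qquad\pi_-w(0)=0,\qquad\pi_+w(T)=0
$$
has a solution $w^\circ_k$ with $|w_k^\circ|\leq CR^{-3}$. It depends only on $k$, $R$, $\beta$ and $\varphi$.

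Let
$$
\fa_\circ:=\coth(\pi\lambda/2),\qquad\fa_\pm:=\fa_\circ\pm1.
$$
Then $\fa_+/\fa_-=\e^{\pi\lambda}$ and $\fa_->0.14$. Choose $\Xi\in[\Lambda^2,\e^{2\pi\lambda}\Lambda^2]$ with $\lambda^{-1}\log\Xi\in2\pi\mZ$. We complete the definition \eqref{rho0} by setting
\begin{gather}
5\varphi:=\frac{5\pi}6+\frac{3s_*}{2\Lambda}+\arg\fm+s_*+s_\sharp-\lambda^{-1}\log\fa_+,\label{phi}\\
m_k^0:=w_k^\circ(0)+\fa_\circ\kappa e_+,\qquad m_k^\pm:=w_k^\circ(0)+\Xi\fa_\pm\kappa e_+.\notag
\end{gather}
These numbers have modulus at most $R^{-5/2}$, as required. The markers of level $k$ start with $m=w_k^\circ(0)+\fb\kappa e_+$, where $\fb=\fa_\circ$ if $k<k_*$ and $\fb=\Xi\fa_\pm$ if $k=k_*$.

\begin{lemma}\label{L51}
On $\Omega_k$, the trajectory $\bz_k$ has amplitude
\begin{align}\label{amp}
\fa=\fb+\frac4\kappa\Re\Big(\e^{5\pi\ii/6}\int_0^{s_1}\e^{-\xi t}\big(A_3-\hat A_3\big)(t)\,\dif t\Big).
\end{align}
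\end{lemma}

\begin{proof}
Write $\bz_k=(d,m)$. By Lemma \ref{L42} and the expansion of $K(z-y)-K(-y)$ in powers of $\bar z/\bar y$,
$$
U_0(t,z)=-\ii\sum_{n=1}^4\bar A_{n+1}\bar z^n+O(R^{-6}),\qquad|z|\leq4.
$$
By \eqref{mark}, the center $z_c$ of the markers satisfies $|\dot z_c|\leq CR^{-2}|z_c|+CR^{-3}$, so $|z_c|\la R^{-3}$. It therefore affects the shape equations only by terms $\la R^{-6}$. For the relative positions \eqref{shape}, the quantity $z_0^n-\frac13\sum_lz_l^n$ equals
$$
m,\qquad2d^2+\tfrac12m^2,\qquad O(|m|),\qquad-6d^4+O(|m|^2)
$$
for $n=1,2,3,4$, respectively. Also $z_1^2-z_2^2=O(|m|)$. As long as $|m|\leq\frac1{10}$, equations \eqref{3v} and \eqref{mark}, Lemma \ref{L44} and Young's inequality give
\begin{align*}
\Big|\dot d-\frac\ii{2\bar d}-\ii\bar A_2^\circ\bar d\Big|&\la|m|^2+R^{-4},\\
\Big|\dot m-\frac{\ii\bar m}{\bar d^2}+\ii\bar A_2^\circ\bar m+2\ii\bar A_3\bar d^2-6\ii\bar A_5^\circ\bar d^4\Big|&\la|m|^3+R^{-6}.
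\end{align*}
Let $m^*(t):=\sup_{s\leq t}|m(s)|$. By \eqref{polar}, the first line implies $|d-d^\circ|\la(m^*)^2+R^{-4}$ as long as $m^*\leq R^{-\delta/2}$. Inserting this into the second line, we find that $v:=\e^{-\ii t/2}m-w_k^\circ$ satisfies
$$
\dot v={\sf L}v+{\sf B}v+f_1+r,\qquad v(0)=\fb\kappa e_+,
$$
where
$$
f_1:=-2\ii\,\e^{-3\ii t/2}\,\overline{(A_3-\hat A_3)},\qquad|f_1|\la R^{-5}\la\kappa,\qquad|r|\la(m^*)^3+R^{-6}.
$$

Consider the largest interval $[0,t']\subset[0,s_1]$ on which $|v(t)|\leq R^{\delta/10}\kappa\e^{\lambda t}$. Since $\kappa\e^{\lambda t}\leq R^{-\delta}$, on this interval we have $m^*\leq R^{-\delta/2}$ and $|{\sf B}v+r|\leq R^{-\delta}\kappa\e^{\lambda t}$. By \eqref{lin} and Duhamel's formula,
\begin{align*}
\Big|\e^{-\lambda t}\pi_+v(t)-\fb\kappa-\int_0^t\e^{-\lambda s}\pi_+f_1\,\dif s\Big|&\la R^{-\delta}\kappa,\\
|\pi_-v(t)|&\la\kappa+R^{-\delta}\kappa\e^{\lambda t}.
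\end{align*}
Hence $|v(t)|\la\kappa\e^{\lambda t}$, and so $t'=s_1$. We conclude that $|m|\la R^{-\delta}$ and $|d-\e^{\ii t/2}|\la R^{-2\delta}$ on $[0,s_1]$. The second condition of Definition \ref{D32} follows from the last display at $t=s_1$, because
$$
\e^{-\lambda t}\pi_+f_1=4\Re\big(\e^{5\pi\ii/6}\e^{-\xi t}(A_3-\hat A_3)\big).\qedhere
$$
\end{proof}

\begin{definition}
Level $k$ carries the bit $\pm$ if $\bz_k$ is a perturbed trajectory on $[0,T]$ with an amplitude $\fa\in[\frac1{10},\Lambda^3]$ such that
$$
\dist\big(\lambda^{-1}\log(\fa/\fa_\pm),2\pi\mZ\big)\leq\tfrac1{10}.
$$
\end{definition}

\begin{lemma}\label{L53}
Let $R$ be large enough. On $\Omega_{k_*}$, level $k_*$ carries the bit given by the sign in $\rho_0^{k_*,\pm}$. If $k<k_*$ and level $k+1$ carries the bit $\pm$, then on $\Omega_k$ so does level $k$, with
\begin{align}\label{close}
|\lambda^{-1}\log(\fa/\fa_\pm)|\leq\tfrac1{10}.
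\end{align}
\end{lemma}

\begin{proof}
By \eqref{kap}, $q^4R^{-5}/\kappa\leq C\e^{6M}$. The error term of \eqref{A3} therefore contributes $O((q+\eps^2)\e^{6M})=o(1)$ to \eqref{amp}. Its main term contributes at most $C\Lambda\e^{6M}=o(\Xi)$, whatever level $k+1$ does. For $k=k_*$ we get $\fa=\Xi\fa_\pm(1+o(1))$, which proves the first assertion.

Let $k<k_*$, and let $\fa'$ be the amplitude of level $k+1$. We have $\zeta_1=-(1-q)R\e^{\ii\varphi}$ and $\e^{-\xi s_*/\Lambda}=\kappa^{1/\Lambda}\e^{3\ii s_*/(2\Lambda)}$. We insert \eqref{A3} into \eqref{amp}, substitute $s=\Lambda t$, and apply \eqref{out2} to $\bz_{k+1}$. This gives
$$
\fa=\fa_\circ+\frac{144|\fm|q^4R^{-5}}{\kappa^{1-1/\Lambda}}\cos\Big(\frac{5\pi}6-5\varphi+\frac{3s_*}{2\Lambda}+\arg\fm+s_c\Big)+o(1),
$$
where $s_c=s_*+s_\sharp-\lambda^{-1}\log\fa'$. By \eqref{kap} and \eqref{phi}, this is \eqref{rec}:
$$
\fa=\fa_\circ+\cos\big(\lambda^{-1}\log(\fa'/\fa_+)\big)+o(1).
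$$
For the bit $+$, the argument of the cosine is within $\frac1{10}$ of $2\pi\mZ$. For the bit $-$, it is within $\frac1{10}$ of $\pi+2\pi\mZ$. Hence $|\fa-\fa_\pm|\leq\frac1{200}+o(1)$. Since $\fa_\pm>0.14$, this implies \eqref{close} and $\fa\geq\frac1{10}$.
\end{proof}

It remains to read the bit from the largest level. Put $s_0:=s_*+s_\sharp-\lambda^{-1}\log\fa_+$ and $t_0:=\tau_0s_0$. In the original variables, with $\tilde x:=x/\ell-R\e^{\ii\varphi}$, define
$$
\phi(x):=10\Big(-\frac1{6\gamma_0}\Re\big(\e^{-\ii s_0}\tilde x^2\big)\chi(\tilde x/R)-0.85\Big).
$$

\begin{lemma}\label{L54}
Let $R$ be large enough, and let $\mu$ be as in {\bf (P)} or {\bf (D)}, in the original variables. On $\bigcap_{k\leq k_*}\Omega_k$ we have $\<\mu_{t_0},\phi\>\leq0$ for the sign $+$, and $\<\mu_{t_0},\phi\>\geq1$ for the sign $-$.
\end{lemma}

\begin{proof}
By Lemma \ref{L53} and induction, level $0$ carries the given bit and satisfies \eqref{close}. In the units of level $0$ the total mass is at most $4$, so the frame $Z$ moves by at most $CT/R$. Lemmas \ref{L42} and \ref{L43} and \eqref{out1} give
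$$
\tfrac1{10}\<\mu_{t_0},\phi\>+0.85=\sqrt{1-Y(s)}\,\cos(\Theta(s)-s)+o(1),\qquad s:=s_0-s_c.
$$
For the sign $+$ we have $|s|\leq\frac1{10}$ and $Y(s)>\frac13$, so the right side is less than $0.85$. For the sign $-$ we have $s\leq-\pi+\frac1{10}<-3$. Then $Y(s)<0.01$ and $|\Theta(s)-s|<0.01$, so the right side exceeds $0.95$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $R$ so large that Lemma \ref{L54} holds. The numbers $\nu_k$ decrease geometrically by \eqref{nuk}, because $\beta>\alpha$. The numbers $1/\gamma_k$ increase geometrically. By Lemma \ref{L41}, in case {\bf (P)},
$$
\sum_{k\leq k_*}\bP(\Omega_k^c)\leq C_R\Big(\nu_0+\frac1{N\gamma_{k_*}}\Big).
$$
Since $\alpha<2$, we can fix $\ell$ so small that $C_R\nu_0\leq\frac14$. This determines $\rho_0$, $t_0$ and $\phi$. Fix $n_*\geq4C_R\vee1$. For large $N$, let $k_*\geq1$ be the largest integer with $N\gamma_{k_*}\geq n_*$. Then $N\gamma_{k_*}\leq n_*/\eps$.

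Let $\bP^\pm$ be the law of the system with initial density $\rho_0^{k_*,\pm}$, and let $\bP$ be its law with initial density $\rho_0$. Put $E^+:=\{\<\mu^N_{t_0},\phi\>\leq0\}$ and $E^-:=\{\<\mu^N_{t_0},\phi\>\geq1\}$. Lemma \ref{L54} gives $\bP^\pm(E^\pm)\geq\frac12$.

The densities $\rho_0^{k_*,\pm}$ and $\rho_0$ agree outside level $k_*$, which has mass $3\gamma_{k_*}$. On that level, $\rho_0^{k_*,\pm}\leq\rho_0/\eta$. Hence
$$
\bE\Big[\Big(\frac{\dif\bP^\pm}{\dif\bP}\Big)^2\Big]=\Big(\int\frac{(\rho_0^{k_*,\pm})^2}{\rho_0}\Big)^N\leq\Big(1+\frac{3\gamma_{k_*}}\eta\Big)^N\leq\exp\Big(\frac{3n_*}{\eps\eta}\Big).
$$
By the Cauchy--Schwarz inequality, $\bP(E^\pm)\geq c_0:=\frac14\exp(-3n_*/(\eps\eta))$. This is \eqref{main}. It implies that the variance of $\<\mu^N_{t_0},\phi\>$ is at least $c_0^2$. By exchangeability, this variance differs from the covariance in \eqref{cov} by $O(1/N)$.
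\end{proof}

\section{Non-uniqueness for the McKean--Vlasov SDE: Proof of Theorem \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T2}]
Decreasing $\beta$ only strengthens the statement, so we may assume that $\alpha<\beta<2\alpha$. Take $\rho_0$, $t_0$ and $\phi$ from Section 5, with $\ell$ so small that also $C_R\nu_0\leq\frac12$ for the constant of Lemma \ref{L41}. For each $k_*$ and each sign, choose $k'\geq k_*+J$ with $C_R\eps^{k'-k_*}\leq\frac12$. Let $\rho^{k_*,\pm}_t$, $t>0$, be the corresponding solution in {\bf (D)}. By Lemmas \ref{L41} and \ref{L54},
\begin{align}\label{sep}
\<\rho^{k_*,+}_{t_0},\phi\>\leq0,\qquad\<\rho^{k_*,-}_{t_0},\phi\>\geq1.
\end{align}
The initial data of these solutions are smooth and supported in a fixed ball. They are bounded by a fixed multiple of $|x|^{-\beta}$, and they agree with $\rho_0$ outside a ball that shrinks to the origin as $k_*\to\infty$. Lemma \ref{L22} therefore applies for every $p\in(1\vee\frac1\alpha,\frac2\beta)$. It yields two weak solutions of \eqref{MV} with initial law $\rho_0$ and the stated regularity. The inequalities \eqref{sep} pass to the limit, so the two laws at time $t_0$ differ.
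\end{proof}

\section{Propagation of chaos in the subcritical case: Proof of Theorem \ref{T3}}

For a kernel $f$, an empirical measure $\mu$ of $N$ distinct points and a probability density $\rho$ with a finite logarithmic moment, put
$$
F_f(\mu,\rho):=\iint_{x\neq y}f(x,y)\,(\mu-\rho)(\dif x)(\mu-\rho)(\dif y).
$$
We use the kernels $g(x-y)$ and $h(x-y)$ of Section 2, and $g_u(x,y):=(u(x)-u(y))\cdot\nabla g(x-y)$. The following estimates are due to Serfaty \cite[Proposition 1.1 and Section 3]{Se}. If $\|\rho\|_{C^1_b}+\|u\|_{W^{1,\infty}}\leq A$, there are numbers $\epsilon_N\to0$, depending only on $A$ and $\alpha$, such that
\begin{align}\label{Ser}
F_g\geq-\epsilon_N,\qquad F_h\geq-\epsilon_N,\qquad|F_{g_u}|\leq C\|\nabla u\|_\infty(F_g+\epsilon_N)+\epsilon_N,
\end{align}
with an absolute constant $C$. Moreover, for every $\psi\in C_c^\infty$,
\begin{align}\label{coer}
|\<\mu-\rho,\psi\>|\leq C_\psi\big((F_g+\epsilon_N)^{1/2}+\epsilon_N\big).
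\end{align}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $p<\infty$. Let $\rho$ be given by Lemma \ref{L22}, applied to mollifications of $\rho_0$. Fix $t>0$. Since $p>2/\alpha$, \eqref{ub} gives $\int_0^t\|\nabla u_s\|_\infty\dif s<\infty$. Put $F^N(s):=F_g(\mu^N_s,\rho_s)$.

{\sc Step 1}. Let $0<s<t$. On $[s,t]$ the solution is smooth, and \eqref{Ser} holds with a common $\epsilon_N$. By It\^o's formula,
$$
\dif F^N=(F_{g_u}-2F_h)\,\dif r+\dif(\text{local martingale}),
$$
where $r$ denotes time. The first term is the usual one for the conservative flow \cite{Se}. The second arises because both arguments of $g$ diffuse and $\Delta^{\alpha/2}g=-h$. Since $F^N+\epsilon_N\geq0$, localization, Fatou's lemma and Gronwall's inequality give
\begin{align}\label{Gr}
\limsup_N\bE F^N(t)\leq\exp\Big(C\int_0^t\|\nabla u_r\|_\infty\dif r\Big)\limsup_N\bE F^N(s).
\end{align}

{\sc Step 2}. We let $s\to0$. By Lemma \ref{L21} and $\bE\,\cE(\mu^N_0)=\frac{N-1}N\cE(\rho_0)$,
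$$
\bE F^N(s)\leq\tfrac{N-1}N\cE(\rho_0)-2\bE\<\mu^N_s,g*\rho_s\>+\cE(\rho_s).
$$
The densities $\rho_s$ are bounded in $L^p$, have bounded moments of order $\alpha/2$, and converge weakly to $\rho_0$. Hence $|g*\rho_s(x)|\leq C\log(2+|x|)$, and $g*\rho_s\to g*\rho_0$ locally uniformly. It follows that $\cE(\rho_s)\to\cE(\rho_0)$. By the last two bounds of Lemma \ref{L21}, also $\bE\<\mu^N_s,g*\rho_s\>\to\cE(\rho_0)$, uniformly in $N$. The right side of \eqref{Gr} therefore tends to $0$ as $s\to0$.

Thus $\bE F^N(t)\to0$. By \eqref{coer}, $\<\mu^N_t-\rho_t,\psi\>\to0$ in probability for every $\psi\in C_c^\infty$. Since $\rho_t$ is a probability measure, this is the asserted convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} D. Albritton and M. Colombo, Non-uniqueness of Leray solutions to the hypodissipative Navier--Stokes equations in two dimensions. \emph{Comm. Math. Phys.} 402 (2023), 429--446.

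\bibitem{Ar} H. Aref, Motion of three vortices. \emph{Phys. Fluids} 22 (1979), 393--400.

\bibitem{BMEG} D. Bandak, A. A. Mailybaev, G. L. Eyink and N. Goldenfeld, Spontaneous stochasticity amplifies even thermal noise to the largest scales of turbulence in a few eddy turnover times. \emph{Phys. Rev. Lett.} 132 (2024), 104002.

\bibitem{BM} E. Bierstone and P. D. Milman, Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{CZ} Z.-Q. Chen and X. Zhang, Harnack inequalities for nonlocal operators with supercritical drifts and their applications. arXiv preprint, November 2025.

\bibitem{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.

\bibitem{Co} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II. arXiv:2610.30655 and arXiv:2611.10211.

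\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux. \emph{J. Amer. Math. Soc.} 4 (1991), 553--586.

\bibitem{FHM} N. Fournier, M. Hauray and S. Mischler, Propagation of chaos for the 2D viscous vortex model. \emph{J. Eur. Math. Soc.} 16 (2014), 1423--1466.

\bibitem{GG} I. Gallagher and T. Gallay, Uniqueness for the two-dimensional Navier--Stokes equation with a measure as initial vorticity. \emph{Math. Ann.} 332 (2005), 287--327.

\bibitem{HN} D. Han-Kwan and T. T. Nguyen, Instabilities in the mean field limit. \emph{J. Stat. Phys.} 162 (2016), 1639--1653.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553.

\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations. arXiv:2611.06117.

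\bibitem{JW} P.-E. Jabin and Z. Wang, Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214 (2018), 523--591.

\bibitem{Lo} E. N. Lorenz, The predictability of a flow which possesses many scales of motion. \emph{Tellus} 21 (1969), 289--307.

\bibitem{MM} Y. Maekawa and H. Miura, Upper bounds for fundamental solutions to non-local diffusion equations with divergence free drift. \emph{J. Funct. Anal.} 264 (2013), 2245--2268.

\bibitem{MR} A. A. Mailybaev and A. Raibekas, Spontaneous stochasticity and renormalization group in discrete multi-scale dynamics. \emph{Comm. Math. Phys.} 401 (2023), 2643--2671.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows. \emph{Comm. Math. Phys.} 154 (1993), 49--61.

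\bibitem{MS} F. Mengual and M. Solera, Sharp nonuniqueness for the forced 2D Navier--Stokes and dissipative SQG equations. arXiv:2601.00331.

\bibitem{Os} H. Osada, Propagation of chaos for the two dimensional Navier--Stokes equation. \emph{Proc. Japan Acad. Ser. A} 62 (1986), 8--11.

\bibitem{Ro} M. Rosenzweig, Mean-field convergence of point vortices to the incompressible Euler equation with vorticity in $L^\infty$. \emph{Arch. Ration. Mech. Anal.} 243 (2022), 1361--1431.

\bibitem{Sc} S. Schochet, The point-vortex method for periodic weak solutions of the 2-D Euler equations. \emph{Comm. Pure Appl. Math.} 49 (1996), 911--965.

\bibitem{Se} S. Serfaty, Mean field limit for Coulomb-type flows (with an appendix with M. Duerinckx). \emph{Duke Math. J.} 169 (2020), 2887--2935.

\bibitem{Sz} A.-S. Sznitman, Topics in propagation of chaos. \emph{Lecture Notes in Math.} 1464, Springer, 1991, 165--251.

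\bibitem{Ta} T. Tao, Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29 (2016), 601--674.

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Zh} X. Zhang, Stochastic Lagrangian particle approach to fractal Navier--Stokes equations. \emph{Comm. Math. Phys.} 311 (2012), 133--155.

\end{thebibliography}

\end{document}
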